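# Hitting Sets for Read-Once Branching Programs of Width 3 and 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Šíma and Žák constructed a polynomial-size hitting set for read-once branching programs of width 3 with acceptance probability $\varepsilon>5/6$, and asked about smaller $\varepsilon$ and about width 4. We first extend their theorem to every constant $\varepsilon>0$, in the same non-oblivious model. Our main result is an explicit hitting set generator for ordered programs of width 4 with seed length $O(\log(n/\varepsilon)\,(\log\log(n/\varepsilon))^3)$, for every $\varepsilon$. This is optimal up to the doubly logarithmic factor. Previously published unconditional bounds for width 4 were quadratic in $\log n$.

## 1. Introduction

A set $H\subseteq\{0,1\}^n$ is an *$\varepsilon$-hitting set* for a class of programs if it contains an accepted input of each program in the class that accepts at least an $\varepsilon$ fraction of all inputs. A *hitting set generator* with *seed length* $s$ maps $\{0,1\}^s$ onto such a set. For read-once branching programs of constant width and $2^{-n}\le\varepsilon\le 1/2$, the optimal seed length is $\Theta(\log(n/\varepsilon))$. Attaining it explicitly is a basic problem in the derandomization of small space.

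Nisan's generator [14] has seed length $O(\log n\log(n/\varepsilon))$ for constant-width *ordered* programs, which read $x_1,\dots,x_n$ in this order. For hitting sets, Hoza and Zuckerman [12] improved this to $O(\log^2n+\log(1/\varepsilon))$.

More is known for width 3. Šíma and Žák [15] obtained polynomial size for $\varepsilon>5/6$, even if the order of reading depends on the input. For ordered programs, Gopalan et al. [11] achieved seed length $\tilde O(\log(n/\varepsilon))$ for all $\varepsilon$. Meka, Reingold and Tal [13] gave a pseudorandom generator with seed length $\tilde O(\log n\log(1/\varepsilon))$. For non-oblivious programs, Chen et al. [6] achieved polylogarithmic seed length.

Width 4 has resisted these methods (see [7, 8]). Doron and Hoza [8] obtained seed length $\tilde O(\log^c n)$, $1\le c<2$, for $\varepsilon=1/\operatorname{polylog}n$. Their result assumes a pseudorandom generator with that seed length and error $1/n$ for permutation programs of width 6.

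We prove two theorems.

- For non-oblivious programs of width 3, the Hamming neighborhood of radius $O(\log(2/\varepsilon))$ of a small-bias set is an $\varepsilon$-hitting set (Theorem 3). This removes the threshold $5/6$ from the main theorem of [15].
- For ordered programs of width 4, seed length $\tilde O(\log(n/\varepsilon))$ suffices for every $\varepsilon$ (Theorem 4). In particular, the conclusion of [8] holds unconditionally with $c=1$.

Section 2 collects definitions and standard facts, and Section 3 treats width 3. Section 4 states the main theorem and outlines its proof, including the ideas taken from earlier work. The proof occupies Sections 5–8. Section 9 lists what remains open.

## 2. Branching programs and small-bias sets

A *program* is a leveled directed multigraph with one source, from which all nodes are reachable. Its last level consists of accepting and rejecting sinks. Every other node queries a variable and has two edges, labeled 0 and 1, to the next level. No path queries a variable twice. The *width* is the largest size of a level. The *value* $V(v)$ is the probability of acceptance from node $v$ on a uniform input. Logarithms are binary.

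A distribution on $\{0,1\}^N$ is *$\beta$-biased* if every character $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ with $S\ne\emptyset$ has expectation at most $\beta$ in absolute value. Such distributions can be sampled efficiently with $O(\log(N/\beta))$ bits [1].

Write $\|g\|=\sum_S|\hat g(S)|$. Replacing the uniform distribution by a $\beta$-biased one changes $\mathbb E g$ by at most $\beta\|g\|$. The norm is submultiplicative, and it equals 1 for the indicator of an affine subspace.

**Lemma 1** (cf. [3, 4])**.**

1. In a program of width 2, the indicator of visiting a given node on level $t$ has norm at most $t+1$.
2. In an ordered program on three states whose transitions are permutations, every positive probability of going from one node to another is at least $1/4$.
3. Consider an ordered program on $w$ states whose transitions are permutations, with arbitrary values in $[0,1]$ on the last level. Let the *weight* of a layer be the largest difference between the values of the two children of a node. The total weight is at most $w^2$.

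*Proof.* (1) The indicators satisfy $e_{t+1}=q+e_t(p-q)$, where $p,q$ are literals or constants. Both $\|q\|$ and $\|p-q\|$ are at most 1.

(2) In one step, the least positive probability of a state drops by at most a factor of 2. It drops only if the support grows, which happens at most twice.

(3) This follows from [4, Lemma 5]. ∎

**Lemma 2.** Let a program of width at most 4 accept with probability at least $\varepsilon$, and put $\xi=\varepsilon/(8n+4)$. There is $\theta\in[0,\varepsilon/2)$ such that no value lies in $(\theta,\theta+\xi]$.

*Proof.* There are at most $4n+1$ nodes, while $(0,\varepsilon/2]$ splits into $4n+2$ intervals of length $\xi$. ∎

Put $U=V-\theta$, and call $v$ *high* if $U(v)>0$. A high node has $U>\xi$. Every high inner node has a high child, high sinks accept, and every level has a node with $U\ge\varepsilon/2$.

## 3. Hamming neighborhoods are sufficient for width 3

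Let $\Omega_c(A)$ be the set of strings within Hamming distance $c$ of $A$.

**Theorem 3.** There is a constant $C$ with the following property. If $A\subseteq\{0,1\}^n$ is the support of an $\varepsilon^2/(Cn^4)$-biased distribution, then $\Omega_{C\log(2/\varepsilon)}(A)$ is an $\varepsilon$-hitting set for all programs of width 3, oblivious or not. For $n\ge2$, such a set is constructible in time $n^{O(\log(2/\varepsilon))}$.

*Proof.* Merge the accepting sinks into one. The *cost* of a path on input $x$ is the number of its edges that disagree with $x$. Since paths are read-once, it suffices to find $x\in A$ and an accepting path of cost $O(\log(2/\varepsilon))$.

*Reaching a node of large value.* Let $r$ be the first level from which on all levels have at most two high nodes. If $r>0$, all nodes on level $r-1$ are high. Hence every input reaches a high node on level $r$ at cost at most 1. Let $u,u'$ be the high nodes on that level, possibly equal, with $U(u)\ge\varepsilon/2$.

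Call a node *branching* if it has two distinct high children. From a high non-branching node there is a *forced* step to its unique high child. This step either uses a double edge or at least doubles $U$.

Take forced steps from $u$ and $u'$ until the two paths meet or one reaches a branching node. In the latter case, one more edge on each path joins them at a high node. Continue with forced steps to the sink or to a branching node, and in the latter case move to the better child. We arrive at a node $z$ with $U(z)\ge\varepsilon/2$.

The single edges on the path from $u'$ to $z$ define a conjunction $Q$ of at most $2\log(1/\xi)+2$ literals. The path from $u$ has at most $\log(2/\varepsilon)+1$ single edges before the meeting point. So every input satisfying $Q$ reaches $z$ at cost at most $\log(2/\varepsilon)+2$. No variable of $Q$ is queried from $z$ onward.

*A corrected walk.* Starting at $z$, follow the input, except that when it leads from $v$ to a child with $U<U(v)/2$, take the other edge. Let $N(x)$ count these corrections. The walk stays on high nodes, so it accepts and has width 2. By Lemma 1(1), $\|N\|=O(n^2)$. On a uniform input, $U$ is a submartingale along the walk.

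Suppose $U$ decreases in a step from $v$ to $v'$. The other child is then the best node of its level, so its $U$ is at least every earlier one. Its $U$ is also at most $3U(v')$. Therefore $U$ always stays at or above a third of its running maximum. In particular $U\ge\varepsilon/6$, and one step raises $U$ to at most $2U+\theta\le5U$.

Consider the phase in which the running maximum lies in $(\rho/2,\rho]$. At a node where a correction is possible, $U$ surely gains at least $\rho/12$. The total gain in the phase is at most $5\rho$. By optional stopping, the expected number of such nodes visited in the phase is at most 60. Summing over the phases gives $\mathbb EN=O(\log(2/\varepsilon))$.

Put $c=\mathbb EN+1$. The function $Q\cdot(c-N)$ has uniform expectation at least $\xi^2/4$ and norm $O(n^2)$. It is therefore positive at some $x\in A$. This $x$ satisfies $Q$ and has $N(x)<c$. ∎

## 4. A hitting set for width 4

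**Theorem 4.** For all $n\ge4$ and $0<\varepsilon\le1$ there is an $\varepsilon$-hitting set generator for ordered programs of width 4 with seed length
$$O\big(\log(n/\varepsilon)\,(\log\log(n/\varepsilon))^3\big).$$
It is computable in time polynomial in $n$ and $\log(1/\varepsilon)$.

By padding, assume $n=2^d$. Put $\Lambda=\lceil\log(n/\varepsilon)\rceil+\Lambda_0$ and $\ell=\log\Lambda$, where the constant $\Lambda_0$ is chosen last and sufficiently large. We will describe an accepted input by $O(\Lambda\ell^3)$ bits, using a decoder that does not know the program. This decoder is the generator. It outputs $0^n$ on malformed descriptions.

### 4.1. The plan of the proof

As in [11], we first turn one state into a rejecting trap. In Section 5 we apply the restrictions of Forbes and Kelley [10] until the program forgets its state within $\Lambda^{O(1)}$ non-permutation layers. Measuring progress by such layers is an idea from [13, 9].

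In Section 6 we cut the computation into $O(\Lambda)$ pieces of noticeable probability, following the milestone method of [12]. Inside a piece, rejection requires an excursion away from the likely states. An excursion uses only two states, so it can be handled by Fourier analysis.

It remains to give every piece its own short label. Writing down the boundaries of the pieces would take $\Lambda\log n$ bits, which is too much. In Section 7 we recognize them by short signatures, as in the probabilistic tries of Belazzougui et al. [2].

Signatures produce false matches, so a label chosen for one piece also affects others. Section 8 shows that this interference is harmless. There are two reasons. Each signature is longer than all the labels it can activate. Also, interference across $r$ levels of the tree is absorbed by about $r$ fresh random bits. Labels are spread by Nisan's recursion [14], which we analyze with the weights of [4].

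### 4.2. Partial programs

A *partial program* has states $1,2,3$ and a start state. Its layer $t$ consists of two partial maps $\varphi_{t,0},\varphi_{t,1}$ on the states. The run applies $\varphi_{t,x_t}$ and *dies* if the result is undefined. An input is accepted if the run survives.

A node is a pair (time, state), and its value is its survival probability. A layer is *invertible* if both maps are permutations, and *singular* otherwise.

Given an ordered program of width 4, let $r$ be its last level consisting of high nodes only. The prefix $0^r$ leads to a high node $v$. From $v$ the run stays on high nodes with probability at least $V(v)-\theta>\xi\ge2^{-\Lambda}$.

Every later level has at most three high nodes. Keep only these, and replace the first $r$ layers by identities. This gives a partial program with survival probability at least $2^{-\Lambda}$. Zeroing the first $r$ bits of any surviving input gives an input accepted by the original program. We include $r$ in the description.

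## 5. Forgetful programs

A partial program is *$m$-forgetful* if, on every interval containing at least $m$ singular layers, the composed map has an image of size at most 1 with probability at least $1/2$.

We use the one-round lemma of Forbes and Kelley [10], combined with the Fourier bound of [5], in the following form.

**Fact 5.** There is a constant $C$ such that the following holds for $n\le2^\Lambda$. Let $T,D\in\{0,1\}^n$ be independent and $2^{-C\Lambda\ell}$-biased, and fix $x_i=D_i$ whenever $T_i=0$. For every ordered program of width 4, the expected acceptance probability after this restriction is within $2^{-8\Lambda}$ of the original one.

Fixing a variable replaces both maps of its layer by the selected map.

**Lemma 6.** Let a partial program survive with probability at least $2^{-\Lambda}$. Some sequence of $O(\ell)$ restrictions from Fact 5 yields a function computed by a $\Lambda^{O(1)}$-forgetful partial program with survival probability at least $2^{-2\Lambda}$.

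*Proof.* For every partial map $\varphi$ that is not a permutation, choose a state $h(\varphi)$ outside its image. The *hole* starts at a state other than the start state. It follows permutations, and it jumps to $h(\varphi)$ under any other map $\varphi$. The run never occupies the hole.

A *drop* occurs when the applied map is undefined or non-injective on the two states other than the hole. A layer is *live* if some input causes a drop there. Restrictions create no new live layers. Consider the following property, which is vacuous for $m=n+1$.

> $I(m)$: In every interval with at least $m$ live layers, and for every initial hole, a drop occurs with probability at least $1/2$.

*One round.* Assume $I(m)$, and apply a random restriction. Call an interval $J$ *long* if, before the restriction, its probability of no drop is at most $2^{-8\Lambda}$ for every initial hole. Absence of drops is recognized in width 4. By Fact 5 and Markov's inequality, these probabilities remain at most $1/2$, except with probability $O(2^{-8\Lambda})$.

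If $J$ is not long, it has fewer than $N=8\Lambda m$ live layers. Put $q=\lfloor(\log N)/6\rfloor$. For each singular layer $i$ choose a bit $a_i$ that selects a non-permutation. Ignore the first $q$ singular layers of $J$. For every other live layer $t\in J$, let $W_t$ consist of the $q$ preceding singular layers. Call $t$ *risky* if, for some $i\in W_t$, some input with $x_i=a_i$ causes a drop at $t$.

The choice $x_i=a_i$ determines the hole. So, by Lemma 1(2), a drop occurs at a risky $t$ with probability at least $8^{-q}/2$, whatever the hole before $W_t$ was. Among $r$ risky layers, at least $r/(q+1)$ have disjoint sets $W_t\cup\{t\}$. As $J$ is not long, $r=O(\Lambda q8^q)$.

A non-risky $t$ ceases to be live once some $i\in W_t$ is fixed to $a_i$. Split these layers into $q+1$ classes, each with disjoint sets $W_t$, and put $k=\lceil40\Lambda/q\rceil$. Any $k$ layers of one class all remain live with probability at most $2(3/4)^{qk}$. Indeed, the necessary condition involves only $O(\Lambda)$ bits of the small-bias string $(T,D)$.

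By the $k$th factorial moment, a class retains $k+N(7/8)^q$ or more live layers with probability at most $2(6/7)^{qk}\le2^{-8\Lambda}$. Otherwise $J$ retains fewer than $m'=\Lambda^{O(1)}m^{1-c}$ live layers, where $c>0$ is an absolute constant.

Likewise, among any $20\Lambda$ consecutive singular layers some $i$ is fixed to $a_i$, except with probability $2^{-8\Lambda}$. By a union bound over intervals, this property and $I(m')$ both hold except with probability $2^{-4\Lambda}$.

If the survival probability is $\sigma\ge2^{-2\Lambda}$, then by Fact 5 it remains at least $\sigma/2$ with probability at least $\sigma/2-2^{-8\Lambda}>2^{-4\Lambda}$. So one restriction achieves all of the above. After $O(\ell)$ rounds we have $I(m)$ with $m=\Lambda^{O(1)}$, and the survival probability is at least $2^{-2\Lambda}$.

*Removing singular layers.* Cut the program into blocks after each layer fixed to a non-permutation. At each cut the hole is independent of the input. Each block has at most $20\Lambda$ singular layers.

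Consider a block between two cuts that has no live layer. At no time can its hole take all three values, since the next singular layer would then be live. So at every time $t$ we can choose a state $z_t$ that is never the hole.

Order the two non-hole states with $z_t$ first. Layer $t$ preserves this order exactly when $\varphi_{t,x_t}(z_{t-1})=z_t$, which depends only on $x_t$. Thus the block acts on its initial pair by a sequence of swaps, each controlled by one variable. Replace it by invertible layers with the same action on that pair. Doing so for all such blocks preserves the computed function.

An interval with $20\Lambda(m+2)$ remaining singular layers contains a cut followed by at least $m$ complete blocks with live layers. After the cut, the image lies in the non-hole pair. By $I(m)$, it shrinks to size at most 1 with probability at least $1/2$. ∎

The restrictions take $O(\Lambda\ell^2)$ bits to describe, and the decoder writes their fixed bits over its output. It remains to find a surviving input for an $m$-forgetful program with $m=\Lambda^{O(1)}$ and survival probability at least $2^{-2\Lambda}$. Put $M=65\Lambda m$.

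## 6. Pieces and excursions

### 6.1. The base

Fix a node $u$ and a time interval starting at $u$ in which the run from $u$ dies with probability at most $1/8$. Define the *base* as follows. Initially it is $\{u\}$. After a singular layer it consists of one most likely state of this run. After an invertible layer it consists of all successors of the previous base.

At every time, the run is in the base with probability at least $7/24$. By Lemma 1(2), **each base node is reached from $u$ with probability at least $1/16$**.

**Lemma 7.** From any node, the probability of passing $M$ singular layers of the interval while staying alive and outside the base is at most $2^{-5\Lambda}$.

*Proof.* Take a segment with $5m$ singular layers. With probability at least $7/24-1/32>1/4$, its map has an image of size at most 1 and the run from $u$ ends it in the base. Then every run through the segment dies or ends in the base. Apply this to $13\Lambda$ consecutive segments. ∎

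### 6.2. Cutting the computation

A *piece* is a pair of nodes $(u,v)$ at times $s<t$. An input *realizes* it if it leads from $u$ to $v$. Let $\alpha$ be the probability of this, and let $\delta$ be the probability that the run from $u$ dies by time $t$.

A piece is *safe* if $\alpha\ge1/16$ and $\delta\le\delta_0=2^{-13}$. It is *short* if it has at most $M+1$ singular layers.

**Lemma 8.** There are $O(\Lambda)$ consecutive pieces leading from the start node to time $n$, each of which is safe, or is short with $\alpha=\Omega(M^{-2})$.

*Proof.* Suppose we have reached $u$ at time $s$, with $V=V(u)\ge2^{-2\Lambda}$. Let $t$ be the last time by which the run from $u$ dies with probability at most $\delta_0$. If $t=n$, finish with a safe piece to a base node.

Otherwise layer $t+1$ is singular. Let $t'$ be the time just before the $M$th last singular layer in $(s,t]$, or $t'=s$ if there are fewer than $M$. The *checkpoints* are $t'$ and the times immediately before and after the singular layers in $(t',t+1]$. There are $O(M)$ of them. Between consecutive checkpoints the value grows by at most a factor of 4.

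For a random run from $u$, let $c$ be its first base node at a checkpoint up to time $t$. Let $v$ be its first checkpoint node, at or after $c$, with value at least $V'=(1+\delta_0/2)V$. We have $V(c)\le16V$, and hence $V(v)\le16V$.

Stop the run at $v$, at death, or at time $t+1$. Optional stopping and Lemma 7 give
$$V\le16V\Pr[v\text{ exists}]+(1-\delta_0)V'+2^{-5\Lambda}.$$
So $v$ exists with constant probability, and some particular pair $(c,v)$ occurs with probability $\Omega(M^{-2})$.

Append the safe piece $(u,c)$ and the short piece $(c,v)$, omitting an empty one. The value has grown by a factor of at least $1+\delta_0/2$, so there are $O(\Lambda)$ iterations. ∎

### 6.3. Excursions and their majorants

Consider a piece with $\delta\le1/8$, and the base defined from its first node. For each base node $b$ just before a singular layer of the piece, define the following *excursions*. They are events about the run started at $b$.

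- For each layer $t$ among the next $M$ singular layers of the piece: the run dies at $t$ without visiting the base again.
- If the piece has that many further singular layers: the run passes all $M$ of them alive without visiting the base again.

The *span* of an excursion is the interval of layers it involves.

**Lemma 9.**

1. If the run from the first node dies within the piece, some excursion occurs.
2. The probabilities of the excursions sum to at most $16\delta+2^{-3\Lambda}$.
3. Each position lies in the spans of $O(M^2)$ excursions.
4. Each excursion is the survival event of a two-state partial program reading at most $4M$ parities of disjoint subsets of its span. We call these subsets its *atoms*.

*Proof.* For (1), consider the last visit to the base. The next layer is singular, because invertible layers preserve membership in the base.

For (2), the events "the run visits $b$ and then makes the fatal excursion $(b,t)$" are disjoint and imply death. Each has at least $1/16$ of the probability of its excursion. The other excursions number at most $3n$ and are bounded by Lemma 7.

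Part (3) is immediate. For (4), there are at most two states outside the base, and each singular layer contributes one variable. In a run of invertible layers, the base grows at most twice, and each growth contributes one variable. While the base has size 1, the other two states are swapped according to one parity. While it has size 2, the remaining state moves deterministically. ∎

**Lemma 10.** Let $E$ be an excursion and $0<\gamma<1/2$. There is a function $g\ge1_E$, depending only on the parities of the atoms, with
$$\mathbb Eg\le\Pr[E]+6\gamma,\qquad\|g\|\le M^{O(\log(1/\gamma))}.$$

*Proof.* Work in the two-state program of Lemma 9(4). Let $B_t$ be the largest value at time $t$. This sequence is nondecreasing and ends at 1. Assume first that $B_0\ge\gamma$.

Whenever the run dies, restart it at a state of largest value. Let $N$ count the deaths, so that $E=\{N=0\}$. By Lemma 1(1), $\|N\|=O(M^2)$.

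The function $\psi(V,B)=3B^{-2}-2VB^{-3}$ is affine in $V$ and nonincreasing in $B$ for $B\ge V$. It also satisfies $\psi(0,B)=3\psi(B,B)$. Hence $3^{N_t}\psi(V_t,B_t)$ is a supermartingale, where $N_t$ and $V_t$ are the current count and value. It follows that $\mathbb E3^N\le3/\gamma^2$.

Let $k$ be the least even integer with $2^k\ge3/\gamma^3$, and put
$$g=\prod_{i=1}^k\frac{N-i}{i}.$$
If $N=0$, then $g=1$. Otherwise $0\le g\le\binom Nk\le3^N2^{-k}$. Thus $\mathbb Eg\le\Pr[E]+\gamma$, and $\|g\|\le(\|N\|+1)^k$.

If $B_0<\gamma$, take the first $t$ with $B_t\ge\gamma$. Each state at time $t$ that has an incoming edge has value below $2\gamma$. Apply the first case from each such state, and add the resulting functions. ∎

## 7. The generator

### 7.1. Marks and regions

The dyadic subintervals of $\{1,\dots,n\}$, called *cells*, form a binary tree with depths $0,\dots,d$. For $\tau\ge1$, let $\operatorname{low}(\tau)$ be the largest power of two dividing $\tau$, and put $\tau^-=\tau-\operatorname{low}(\tau)$. The *chain* of $\tau$ is $\tau,\tau^-,\tau^{--},\dots,0$. It has length $O(\ell)$. Every depth in $[\tau,\tau+\operatorname{low}(\tau))$ has $\tau$ in its chain.

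We mark cells in three steps.

1. Mark the leaf $\{t\}$ for the end time $t$ of each piece from Lemma 8.
2. Mark both children of each cell whose two children contain marked leaves.
3. For each marked cell, mark its ancestors at all depths in the chain of its depth.

There are $R=O(\Lambda\ell)$ marked cells, called *marks*, and each contains a marked leaf.

The *region* of a mark $a$ consists of the positions whose deepest marked ancestor is $a$. By step 2, a non-leaf mark has either one maximal marked proper descendant or two that are siblings. Its region is therefore $a$ minus one cell. So every region consists of at most two intervals, each lying within one piece.

**Lemma 11.** For some $\eta=\Lambda^{-O(1)}$, the pieces can be subdivided into these intervals so that every new piece has $\alpha\ge\eta$, and every new piece that is not short has $\alpha\ge64\delta+\eta$.

*Proof.* Run an old piece on a uniform input, recording the states at the at most $2R$ boundaries.

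If the piece is safe, call a transition between consecutive boundaries bad when its parameters satisfy $\alpha<64\delta+\eta$. Summing over the three possible targets, a bad transition occurs with probability at most $192\delta_0+6R\eta<1/16$. So some run realizes the old piece without bad transitions.

If the old piece is short, call a transition bad when $\alpha<\eta$. The bound is then $6R\eta$, which is below the probability of the piece for suitable $\eta$. ∎

From now on, "piece" refers to this subdivision.

### 7.2. The seed

Let $K=2^\kappa$ be a power of two in $[\Lambda^{C},2\Lambda^{C})$, where $C$ is a large constant. In particular, $K\ge4MR$.

Arrange the marks in a tree in which the *parent* of a mark of depth $\tau$ is its ancestor at depth $\tau^-$. The subtree rooted at $b$ is the *family* of $b$, and $f(b)$ is its size. Let $F_\tau$ be the sum of $f(b)$ over the marks of depth $\tau$. Each mark lies in $O(\ell)$ families, so $\sum_\tau F_\tau=O(\Lambda\ell^2)$.

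A *window* is a dyadic subinterval $\omega$ of $[0,2^e)$, where $2^e$ is the least power of two exceeding $d$. Windows are intervals of depths, not of positions. Put $D_\omega=C'\kappa^2(|\omega|+\kappa)$ for a large constant $C'$, and $D=\max_\omega D_\omega$.

The seed specifies the following data.

1. The tree of marks with their depths, **but not their locations**. Each mark $b$ also has a *label* $y_b\in\mathbb F_K$ and a *signature* of $4f(b)\kappa$ bits.
2. For each depth $\tau\ge1$ that has marks, a $K^{-4F_\tau}$-biased string $Z_\tau$. It lists an entry $Z_\tau(b,r)$ of $4f(b)\kappa$ bits for each mark $b$ of depth $\tau$ and each $r\in\{0,1\}^{\operatorname{low}(\tau)}$.
3. For each depth $\tau<d$, an invertible affine map $\pi_\tau$ of $\mathbb F_K$.
4. For each window $\omega$, a vector $A_\omega\in\mathbb F_2^D$ supported on the first $D_\omega$ coordinates.
5. A $2^{-D}$-biased string $\Gamma$. It lists a row $\Gamma_{k,y}\in\mathbb F_2^D$ for each position $k$ and each $y\in\mathbb F_K$.

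Both $\sum_\tau\operatorname{low}(\tau)$ and $\sum_\omega|\omega|$ are $O(\Lambda\ell)$, and there are $O(\Lambda)$ windows. The string $Z_\tau$ costs $O(\operatorname{low}(\tau)+\ell+F_\tau\kappa)$ bits, and $\Gamma$ costs $O(\Lambda+D)$. The total is $O(\Lambda\ell^3)$ bits.

### 7.3. The output

The *address* of a cell of depth $\tau\ge1$ is the binary path to it from its ancestor at depth $\tau^-$. The cell *matches* a mark $b$ of depth $\tau$ if $Z_\tau(b,\text{address})$ equals the signature of $b$.

The root cell is a *copy* of the root mark. Any other cell is a copy of $b$ if it matches $b$ and its ancestor at depth $\tau^-$ is a copy of the parent of $b$. If several marks qualify, take the first.

Labels propagate down the tree of cells. A cell of depth $\tau$ with label $y$ passes $y$ to its left child and $\pi_\tau(y)$ to its right child. A copy of $b$ discards the label it receives and uses $y_b$.

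The *anchor* of a position $k$ is the deepest copy containing it. If the anchor has depth $\tau$ and the leaf $\{k\}$ has label $y$, the output bit is
$$x_k=\bigoplus_{\omega\ni\tau}\langle\Gamma_{k,y},A_\omega\rangle.\tag{1}$$
All of this is computable from the seed in polynomial time.

### 7.4. Choosing the seed

Choose all objects in items 2–5 independently at random. Let the signature of $b$ be $Z_\tau(b,r)$, where $r$ is the true address of $b$.

Call a quantity *negligible* if it is at most $\Lambda^{O(1)}K^{-1/4}$, with an exponent independent of $C$. A nonnegative variable with mean $\Lambda^{O(1)}K^{-1/2}$ is negligible except with negligible probability.

Let $v_1,\dots,v_p$ be distinct cells and let $b_1,\dots,b_p$ be marks with $b_i\ne v_i$. Suppose that all have depth $\tau$ and the same ancestor at depth $\tau^-$. The conditions "$v_i$ matches $b_i$" are linearly independent equations in $Z_\tau$. Therefore
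$$\Pr[v_i\text{ matches }b_i\text{ for all }i]\le K^{-4\sum_if(b_i)}+K^{-4F_\tau}.\tag{2}$$

Let $\mathcal G$ be the event that no cell containing a marked leaf matches a different mark with the same ancestor at depth $\tau^-$. By (2), $\mathcal G$ fails with negligible probability. On $\mathcal G$, induction on depth shows that the only copies containing marked leaves are the marks, each a copy of itself.

In the analysis we *declare* every mark to be a copy of itself. On $\mathcal G$ this changes nothing.

We choose the labels from the deepest marks upward. The output on the region of $a$ involves only $y_a$ and labels of strictly deeper marks. Write $x^y$ for this output when $y_a=y$. Let $y_a$ be the first $y$ for which $x^y$ realizes the pieces of the region, or $0$ if there is none.

Let $\mathcal D_\tau$ consist of $\Gamma$, all $Z_\sigma$ and $\pi_\sigma$ with $\sigma\ge\tau$, and all $A_\omega$ with $\omega$ meeting $[\tau,\infty)$. We have the following dependence property:
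$$\text{the labels of the marks of depth at least }\tau\text{ are functions of }\mathcal D_\tau.\tag{3}$$
Indeed, follow the chain of a cell lying strictly inside a mark $a$. The first depth that is at most the depth of $a$ belongs to the chain of $a$, so the ancestor there is a mark. Thus the copies inside $a$ are determined by strings $Z_\sigma$ of greater depth than $a$. Now (3) follows from (1) by downward induction.

It remains to show that each region has a successful label, except with negligible probability.

## 8. The analysis of a region

Fix a mark $a$ of depth $\tau_0$ with a nonempty region. Define
$$\tau_1=\tau_0+1,\qquad\tau_{j+1}=\tau_j+\operatorname{low}(\tau_j)\quad(j\ge1),$$
stopping at the first $\tau_{s+1}>d$. Then $s=O(\ell)$, and $\operatorname{low}(\tau_j)$ increases with $j\ge1$. Each $\tau_j^-$ belongs to the chain of $\tau_0$. Thus all cells of depth $\tau_j$ in $a$ have the same ancestor at depth $\tau_j^-$, and that ancestor is a mark. Those cells that meet the region are unmarked, so (2) applies to them.

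We use two kinds of windows, both of length $\operatorname{low}(\tau_j)$:
$$\omega_j^-=[\tau_j^-,\tau_j)\quad(1\le j\le s+1),\qquad\omega_j^+=[\tau_j,\tau_{j+1})\quad(1\le j\le s).$$

Let $O_0$ be the set of positions of the region whose anchor is $a$. For $j\ge1$, let $O_j$ be the set of those whose anchor has depth in $\omega_j^+$. Equivalently, $j$ is the largest index for which the ancestor at depth $\tau_j$ is a copy. If that ancestor is a copy of $b$, then the anchor is a copy of a member of the family of $b$.

Write $O_{\ge j}=O_j\cup\dots\cup O_s$. By (3), for $j\ge1$ the set $O_{\ge j}$ and the output on it are functions of $\mathcal D_{\tau_j}$. By (2), each position of the region lies outside $O_0$ with probability at most $1/K$.

### 8.1. Avoiding excursions

**Lemma 12.** Consider a piece of the region that is not short. Except with negligible probability, the fraction of labels $y$ for which $x^y$ causes one of its excursions is at most $64\delta$ plus a negligible term.

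*Proof.* An excursion has *class* $i$ if the smallest cell containing its span has depth in $[\tau_{i-1},\tau_i)$. Since $\tau_i-\tau_0\le\operatorname{low}(\tau_i)$, Lemma 9(3) shows that class $i$ has $O(M^22^{\operatorname{low}(\tau_i)})$ members.

For each of them take the majorant $g$ of Lemma 10 with $\gamma=2^{-\operatorname{low}(\tau_i)}/K$. Over all excursions, the sum of the $\gamma$'s is negligible, and
$$\sum\mathbb Eg\le16\delta+\text{negligible}.\tag{4}$$
Let $L_i$ be one plus the sum of the norms in class $i$. Then $\log L_i=O(\ell(\operatorname{low}(\tau_i)+\kappa))$. For large $C'$, every window of length at least $\operatorname{low}(\tau_i)$ satisfies
$$L_i^\kappa\,2^{1-D_\omega}\le\min(\gamma,K^{-\kappa}).\tag{5}$$

*An averaging principle.* For a set $O$ of positions, put $g[O]=\sum_{S\subseteq O}\hat g(S)\chi_S(x)$. This is the mean of $g$ when the bits outside $O$ are made uniform. It is nonnegative and depends only on the atoms contained in $O$.

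Fix the $Z$'s and $\pi$'s, and let $O\subseteq O'$. Suppose that the bits on $O$ do not depend on $A_\omega$. Suppose also that the positions of $O'\setminus O$ have fixed leaf labels and anchor depths in $\omega$.

By (1), averaging over $A_\omega$ kills a character with $S\subseteq O'$, $S\not\subseteq O$, unless a particular nonempty sum of rows of $\Gamma$ vanishes on the first $D_\omega$ coordinates. That has probability at most $2^{1-D_\omega}$. So, for $g$ in class $i$ and a window satisfying (5),
$$\mathbb E_{A_\omega}\,g[O']\le g[O]+\zeta(\Gamma),\qquad\zeta\ge0,\quad\mathbb E_\Gamma\,\zeta\le\gamma.\tag{6}$$

*Step 1: interference from smaller cells.* Fix $g$ in class $i$. Put $\Phi_j=g[O_{\ge j}]$, so that $\Phi_{s+1}$ is the uniform mean of $g$. We claim that for $i\le j\le s$,
$$\mathbb E(\Phi_j-\Phi_{j+1})^+\le\frac3K\,(\mathbb E\Phi_{j+1}+\gamma).\tag{7}$$

For an atom $\lambda$, let $G_\lambda$ be the set of cells of depth $\tau_j$ that meet $\lambda\setminus O_{\ge j+1}$. The atom lies in $O_{\ge j}$ exactly when all cells of $G_\lambda$ are copies. Let $G$ be the union of $G_\lambda$ over these atoms. If $G=\emptyset$, then $\Phi_j=\Phi_{j+1}$.

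Otherwise, the only additional labels on which $\Phi_j$ depends belong to the families of the marks copied in $G$. Put $F=F_{\tau_j}$, and let $b(v)$ be the mark copied by $v$. The number $W$ of assignments to these labels satisfies
$$W\le\min\Big(K^F,\ \prod_{v\in G}K^{f(b(v))}\Big).$$
Bound $\Phi_j$ by the sum of its values over all $W$ assignments, and apply (6) to each, with $\omega=\omega_j^+$. This is allowed because $A_\omega$ is not part of $\mathcal D_{\tau_{j+1}}$. We obtain
$$\mathbb E(\Phi_j-\Phi_{j+1})^+\le\mathbb E\big[1_{G\ne\emptyset}\,W\,(\Phi_{j+1}+\gamma)\big].$$

Condition on $\mathcal D_{\tau_{j+1}}$. This fixes $\Phi_{j+1}$ and all sets $G_\lambda$, while $Z_{\tau_j}$ remains random. A possible $G$ of size $p$ is a union of at most $p$ sets $G_\lambda$, so it has at most $(4M)^p$ possibilities. By (2), for $1\le p\le F$,
$$\mathbb E[1_{|G|=p}W]\le(4MR)^p\,(K^{-3p}+K^{-3F})\le2K^{-2p}.$$

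If $|G|>F$, some union of at most $F$ sets $G_\lambda$ has at least $F$ cells, all of them copies. Its first $F$ cells have at most $(4M)^F$ possibilities. By (2), this case has probability at most $2K^{-2F}$, so it contributes at most $2K^{-F}$. Altogether $\mathbb E[1_{G\ne\emptyset}W]\le3/K$, which proves (7).

Iterating (7) gives $\mathbb E\Phi_j\le2(\Phi_{s+1}+\gamma)$. Summed over all excursions and all $j$, the positive increments therefore have mean $O(\ell/K)$. Together with (4), this shows that except with negligible probability
$$\sum_i\ \sum_{g\text{ in class }i}g[O_{\ge i}]\le16\delta+\text{negligible}.\tag{8}$$

*Step 2: excursions inside a false copy.* The span of an excursion of class $i$ lies in one cell of depth $\tau_{i-1}$. Call the excursion *captured* if this cell lies in a copy of depth $\tau_j$ for some $1\le j<i$. Take the largest such $j$, and let $b$ be the copied mark.

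All positions of the span outside $O_{\ge i}$ then lie in $O_j$. They use only labels from the family of $b$, and their anchor depths lie in $\omega_i^-$. In particular, the excursion does not depend on $y_a$.

The match with $b$ has probability at most $2K^{-4f(b)}$ and is independent of $\mathcal D_{\tau_i}$. Sum over $b$ and over the $K^{f(b)}$ label assignments, and apply (6) with $\omega=\omega_i^-$. This gives
$$\mathbb E[1_{\text{captured}}\;g(x)]\le2RK^{-3}\,(\mathbb E\Phi_i+\gamma).$$
Hence, except with negligible probability, no captured excursion occurs.

*Step 3: the remaining excursions.* Fix a class $i$. Let $h$ be the sum of its non-captured majorants, and put $\mu=h[O_{\ge i}]$. The relevant positions outside $O_{\ge i}$ all lie in $O_0$, and $\tau_0\in\omega_i^-$. Moreover, $\mu$ does not depend on $A=A_{\omega_i^-}$.

The maps $\pi_\tau$ are permutations. So distinct labels $y_1,\dots,y_\kappa$ of $a$ give distinct leaf labels at each position of $O_0$, and they use distinct rows of $\Gamma$. Expanding the product into characters as in (6), and using (5), we get
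$$\mathbb E_A\prod_{r=1}^\kappa h(x^{y_r})\le\mu^\kappa+\zeta,\qquad\zeta\ge0,\quad\mathbb E\zeta\le K^{-\kappa}.$$

Put $\vartheta=4(\mu+\kappa/K)$. If at least $\vartheta K$ labels have $h(x^y)\ge1$, then at least $(\vartheta K/2)^\kappa$ ordered tuples of distinct labels have product at least 1. By Markov's inequality over $A$, followed by averaging over the other data, this has probability at most
$$2^{-\kappa}+\Big(\frac K{2\kappa}\Big)^\kappa K^{-\kappa}\le\frac2K.$$
Summing $\vartheta$ over the $O(\ell)$ classes and using (8) completes the proof. ∎

### 8.2. Reaching the prescribed nodes

A *test* is an ordered program with a constant number of states, whose layers outside the region are identities.

Call a cell $v\subseteq a$ *free* if no cell $v'$ with $v\subseteq v'\subsetneq a$ is a copy. This depends only on the $Z$'s. The output on a free cell, and on each of its children, is a function of the label that the cell receives.

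Let $v$ be a free non-leaf cell of depth $\tau$. Compare the test's behavior when the children receive $(y,\pi_\tau(y))$, for uniform $y$, with its behavior when they receive independent uniform labels. Let $\Delta_v$ be the sum, over all initial, middle and final states, of the absolute differences of the corresponding probabilities.

By (3), the two functions from labels to outputs do not depend on $\pi_\tau$. For fixed $X,Y\subseteq\mathbb F_K$, the fraction of $y$ with $y\in X$ and $\pi_\tau(y)\in Y$ has mean $|X||Y|/K^2$ and variance at most $1/K$. Hence, given the $Z$'s,
$$\mathbb E\Delta_v=O(K^{-1/2}).\tag{9}$$

For a free leaf $\{k\}$, let $\Delta_{\{k\}}$ be the absolute value of the mean of $(-1)^{x_k}$ over its label. By (1), the signs for two distinct labels have correlation at most $1/K$ over $\Gamma$ and the $A$'s. So (9) holds for leaves as well.

**Lemma 13.** Let a test have total weight $\Lambda^{O(1)}$. Except with negligible probability, the fraction of labels $y$ for which it accepts $x^y$ is within a negligible term of its uniform acceptance probability.

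*Proof.* Let $w(v)$ be the total weight of the layers in a cell $v$. Along any path through $v$, the value changes by at most $w(v)$. Let $e(v)$ be the largest absolute expected change, over all initial states, when $v$ receives a uniform label.

We always have $e(v)\le w(v)$. A free leaf has $e(v)\le w(v)\Delta_v$. A free cell with children $v_0,v_1$ has
$$e(v)\le e(v_0)+e(v_1)+w(v)\Delta_v.$$
Consequently,
$$e(a)\le\sum_{k\text{ in the region}}w(\{k\})\Big(1_{k\notin O_0}+\sum_{\text{free }v\ni k}\Delta_v\Big).$$
By (9), this has mean $\Lambda^{O(1)}K^{-1/2}$. ∎

We apply Lemma 13 to a piece $(u,v)$ of the region. The composed map on an interval is computed by a test whose states are the 64 partial maps. Invertible layers permute these states. By Lemma 1(3), such a test has weight $O(M)$ if the interval has at most $M+1$ singular layers.

If the piece is short, this test recognizes the inputs that realize it. Since $\alpha\ge\eta$, at least an $\eta/2$ fraction of the labels realize the piece, except with negligible probability.

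If the piece is not short, take a suffix with $M$ singular layers, and test whether the image of its map is contained in $\{v\}$. By forgetfulness, this test accepts with probability at least $\alpha-2^{-5\Lambda}$. If it accepts and no excursion occurs, the piece is realized, by Lemma 9(1). By Lemmas 11–13, except with negligible probability, the fraction of realizing labels is at least
$$\alpha-64\delta-\text{negligible}\ge\eta/2.$$

### 8.3. The end of the proof

Suppose that the region has two pieces, and write it as $a\setminus a'$ for a cell $a'$. The cells $v$ with $a'\subsetneq v\subsetneq a$ are unmarked and contain marked leaves. On $\mathcal G$ they are free, as is $a$.

Proceed downward from $a$ through these cells, replacing the labels of the two children by independent uniform ones. This changes the acceptance probability of any test by at most $\sum_v\Delta_v$. By (9), the sum is negligible except with negligible probability. After the replacements, the two pieces receive independent inputs.

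Apply this to the three tests "the first piece is realized", "the second piece is realized" and "both are realized". The fraction of labels realizing both pieces is then at least $\eta^2/4$ minus a negligible term. This is positive for large $C$.

Finally, take a union bound over the $R$ regions. For large $C$, with positive probability $\mathcal G$ holds and every region has a successful label. For such a seed the output realizes all pieces, so the run survives.

Write the restrictions of Lemma 6 over this output, and zero the prefix from Section 4.2. The resulting input is accepted by the original program, and its description has $O(\Lambda\ell^3)$ bits. This proves Theorem 4. ∎

## 9. Conclusion

Šíma and Žák asked for smaller acceptance probabilities and for larger width. Theorem 3 gives polynomial-size hitting sets in their model for every constant $\varepsilon>0$. Theorem 4 gives nearly optimal seed length for ordered programs of width 4 over the whole range of $\varepsilon$, including $\varepsilon\le1/n$.

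The ultimate goal is size $\operatorname{poly}(n/\varepsilon)$ for every constant width, and we do not reach it. Theorem 3 is polynomial only for constant $\varepsilon$. Theorem 4 needs a known variable order and loses a factor $(\log\log(n/\varepsilon))^3$ in the seed length. For width 5, an excursion has three states and can compute products in $S_3$, and we have no analogue of Lemma 10 for that case.
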